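\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbf Z}\newcommand{\Q}{\mathbf Q}\newcommand{\C}{\mathbf C}
\newcommand{\A}{\mathcal A}\newcommand{\B}{\mathcal B}
\newcommand{\W}{\mathcal W}\newcommand{\PP}{\mathcal P}
\newcommand{\LL}{\mathfrak L}\newcommand{\g}{\mathfrak g}
\newcommand{\te}{\tilde e}\newcommand{\tf}{\tilde f}
\newcommand{\ve}{\varepsilon}\newcommand{\vp}{\varphi}\newcommand{\la}{\lambda}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\wt}{wt}
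\DeclareMathOperator{\df}{def}

\begin{document}

\title[Crystals for Beauville--Mukai and Hitchin fibres]
{Geometric Construction of Crystals for the Fibres of
Beauville--Mukai and Hitchin Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be any projective curve in a K3 surface, an abelian surface, or
the cotangent bundle of a curve of genus at least two. We show that the
Lagrangian components of the stacks of semistable sheaves supported on
$C$ form the crystal $B(\infty)$ of a generalized Kac-Moody algebra. In
Euler characteristic one, the Lagrangian components of the fibres of the
support map form a union of highest weight crystals $B(\la)$. This
extends the known case of ADE configurations of smooth rational curves
to curves with arbitrary singularities, genera and multiplicities.
\end{abstract}

\maketitle

\section*{Introduction}

Crystals give a way to list the irreducible components of a Lagrangian
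variety. Kashiwara and Saito found $B(\infty)$ in the components of
Lusztig's nilpotent varieties \cite{KS}, and Saito found $B(\la)$ in
Nakajima's quiver varieties \cite{Sa}. Kang, Kashiwara and Schiffmann
extended both results to quivers with loops and generalized Kac-Moody
algebras \cite{KKS1,KKS2}. Bozec gave a different extension \cite{Bo1}.

The fibres of Beauville--Mukai and Hitchin systems are Lagrangian
varieties of a more global kind. They parametrize sheaves on a
symplectic surface with prescribed support, and it is a basic problem to
describe their components when the support is reducible and non-reduced.
Reduced curves are treated in \cite{MRV}, and the global nilpotent cone
in \cite{Bo2,Se}. Pouchin constructed loop crystals for weighted
projective lines \cite{Po}. Recently Lee showed that removing the curves
of an ADE configuration from the support makes the components of
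Beauville--Mukai fibres into a union of highest weight crystals
\cite{Le}. His operators use the rigid sheaves $\mathcal O_{C_i}(-1)$.
For a general configuration, the stable sheaves that one has to remove
move in families, have self-extensions, and may themselves have
reducible or non-reduced support.

In this article we treat arbitrary configurations. The simple roots are
the Lagrangian families of stable sheaves, together with the multiples
of the one-dimensional families, and the Cartan matrix is the negative
of the intersection form. We prove the following.
\begin{itemize}
\item The Lagrangian components of the stacks of semistable sheaves form
the crystal $B(\infty)$ (Theorem \ref{T:sheaves}).
\item In Euler characteristic one, the Lagrangian components of the
fibres form a union of crystals $B(\la)$ for the algebra attached to any
proper subcurve (Theorem \ref{T:BM}).
\item Every Lagrangian component is obtained, by Kashiwara operators and
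changes of stability, from components supported on multiples of a single
integral curve (Corollary \ref{C:gen}).
\end{itemize}
We do not classify the stable components on a multiple of one integral
curve. For the nilpotent cone, see \cite{Bo2}. A component is called
Lagrangian if it has the largest possible dimension. Remark \ref{R:pure}
lists standard cases in which all components are Lagrangian.

The proof uses only the 2-Calabi--Yau property. We define the operators
by generic fibrations, as in \cite{KS,KKS1,KKS2}. In \cite{KKS1,KKS2},
repeated simple factors with self-extensions are excluded by a regular
semisimplicity condition. Here a dimension estimate, adapted from
Crawley-Boevey \cite{CB2}, shows that a general object has no such
repetition unless the simple factor moves in a one-dimensional family.
The identification of $B(\la)$ through $B(\infty)\ot T_\la\ot C$ follows
\cite{KKS2}. The idea of taking stable objects as generators of a
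crystal appears in the face crystals of Tingley and Webster \cite{TW}.
At the level of algebras, Davison, Hennecart and Schlegel Mejia attach
generalized Kac-Moody algebras to 2-Calabi--Yau categories by
cohomological methods \cite{DHS}. Our proof does not use their theorem.

\section{The Crystals $B(\infty)$ and $B(\la)$}

Let $I$ be a countable set. Let $(a_{ij})_{i,j\in I}$ be a symmetric
integer matrix with $a_{ii}\in\{2,0,-2,\dots\}$ and $a_{ij}\le0$ for
$i\ne j$. An index $i$ is \emph{real} if $a_{ii}=2$, and
\emph{imaginary} otherwise. Fix a weight lattice with linearly
independent simple roots $\alpha_i$ and coroots $h_i$, large enough to
contain the dominant weights used below. Let $U_q(\g)$ be the associated
quantum generalized Kac-Moody algebra. The crystals $B(\infty)$ and
$B(\la)$ of $U_q^-(\g)$ and of the irreducible module $V(\la)$ are
constructed in \cite{JKK}.

We use abstract crystals in the sense of \cite{JKKS}, and write
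$\wt_i=\langle h_i,\wt\rangle$. Thus $\vp_i=\ve_i+\wt_i$, the operators
$\te_i$ and $\tf_i$ are partial inverses, and $\tf_i$ lowers the weight
by $\alpha_i$. It raises $\ve_i$ by one if $i$ is real, and preserves
$\ve_i$ if $i$ is imaginary. On a tensor product,
\begin{equation}\label{E:tensor}
\begin{aligned}
\ve_i(b\ot b')&=\max\bigl(\ve_i(b),\,\ve_i(b')-\wt_i(b)\bigr),\\
\tf_i(b\ot b')&=\begin{cases}\tf_ib\ot b'&\text{if }\vp_i(b)>\ve_i(b'),\\
b\ot\tf_ib'&\text{otherwise.}\end{cases}
\end{aligned}
\end{equation}

\begin{example}
The elementary crystal $B_i=\{b_i(-m)\,;\,m\ge0\}$ has
$\wt b_i(-m)=-m\alpha_i$ and $\tf_ib_i(-m)=b_i(-m-1)$. The value
$\ve_i(b_i(-m))$ is $m$ for real $i$ and $0$ for imaginary $i$. For
$j\ne i$ we have $\ve_j=-\infty$ and $\tf_j=0$.
\end{example}

\begin{example}
The crystal $T_\la=\{t_\la\}$ has weight $\la$ and all $\ve_i=-\infty$.
The crystal $C=\{c\}$ has weight $0$ and all $\ve_i=0$. All operators
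vanish on both.
\end{example}

\begin{prop}[\cite{JKKS}]\label{P:rec}\hfill

{\rm(a)} Let $B$ be a crystal with weights in
$-\sum_i\Z_{\ge0}\alpha_i$ and a unique element $b_0$ of weight $0$.
Suppose that for every $b\ne b_0$ some $\te_ib$ is nonzero. Suppose also
that for every $i$ there is a strict embedding $B\to B\ot B_i$ sending
$b_0$ to $b_0\ot b_i(0)$. Then $B\cong B(\infty)$.

{\rm(b)} For dominant $\la$, the crystal $B(\la)$ is isomorphic to the
connected component of $\mathbf 1\ot t_\la\ot c$ in
$B(\infty)\ot T_\la\ot C$.
\end{prop}

\section{Lagrangian Components}

We work over $\C$. Let $\mathcal C$ be one of the following categories.
\begin{itemize}
\item[(i)] Coherent sheaves on a symplectic surface $S$, supported on a
union of distinct integral projective curves $C_1,\dots,C_r$. The
\emph{class} $[A]\in\Z_{\ge0}^r$ lists the generic lengths of $A$ along
the $C_j$. We identify it with the divisor $\sum_j[A]_jC_j$, and put
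$(D,D')=-D\cdot D'$.
\item[(ii)] Finite-dimensional modules over the preprojective algebra of
a quiver with $r$ vertices. The class is the dimension vector, and
$(\ ,\ )$ is the symmetrized Euler form.
\end{itemize}
In both cases the form is symmetric and even. The spaces $\Hom(B,A)$,
$\Ext^1(B,A)$ and $\Hom(A,B)^*$ are the cohomology groups of a complex
that varies algebraically in families. They fit into long exact
sequences in each variable, and
\begin{equation}\label{E:CY}
\dim\Hom(B,A)-\dim\Ext^1(B,A)+\dim\Hom(A,B)=([A],[B]).
\end{equation}
This is Serre duality and Riemann--Roch in case (i). For case (ii), see
\cite[Lemma 1]{CB1}.

Put $p(\gamma)=1-\frac12(\gamma,\gamma)$. For a constructible set $X$ of
objects of class $\gamma$ in the moduli stack, define the \emph{defect}
\[
\df X=-\tfrac12(\gamma,\gamma)-\dim X,
\]
where $\dim$ is the stack dimension. For a set of pairs $(A,B)$, we
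subtract the dimension from $-\frac12([A],[A])-\frac12([B],[B])$. A
\emph{Lagrangian component} of $X$ is an irreducible component of its
closure that has defect $0$.

\begin{defi}\label{D:adm}
A full subcategory $\A\subset\mathcal C$ is \emph{admissible} if the
following conditions hold.
\begin{itemize}
\item[(a)] It is closed under kernels, cokernels and extensions, and its
nonzero objects have nonzero class.
\item[(b)] Its objects of class $\gamma$ form a constructible set
$\LL(\gamma)$ in a stack of finite type.
\item[(c)] Its simple objects of class $\gamma$ form a constructible set
of dimension at most $p(\gamma)$ in the moduli space of objects with
$\End=\C$.
\end{itemize}
\end{defi}

Fix an admissible $\A$. By (a), it is abelian of finite length. For each
$\gamma$, divide the simple objects of class $\gamma$ into finitely many
disjoint irreducible constructible sets of dimension $p(\gamma)$, called
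\emph{families}, and a remainder of smaller dimension. For a family $Z$,
write $\gamma_Z$ for its class and $p_Z=p(\gamma_Z)$. Let $\A_Z$ be the
subcategory of objects whose composition factors all lie in $Z$. It is
again admissible.

For simple objects $L\not\cong L'$, equation \eqref{E:CY} gives
\begin{equation}\label{E:simple}
\dim\Ext^1(L,L)=2p([L]),\qquad \dim\Ext^1(L,L')=-([L],[L']).
\end{equation}

\begin{lem}\label{L:fib}
Let $T$ be a constructible set of pairs $(A,B)$ of fixed classes on
which $h=\dim\Hom(A,B)$ is constant. Let $E(T)$ be the stack of exact
sequences $0\to A\to P\to B\to0$ with $(A,B)\in T$. Then
\[
\df E(T)=\df T-h .
\]
The components of maximal dimension of $E(T)$ and of $T$ correspond
bijectively. A general point of such a component is a general extension
class over a general pair.
\end{lem}

\begin{proof}
Stratify $T$ so that $\dim\Hom(B,A)$ is also constant. Over each reduced
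stratum, $E(T)$ is a vector bundle stack with fibre
$[\Ext^1(B,A)/\Hom(B,A)]$. By \eqref{E:CY}, this fibre has dimension
$h-([A],[B])$.
\end{proof}

The map that sends an exact sequence to its middle term is
representable. So it does not increase dimension, and it preserves
dimension when its fibres are finite.

\begin{lem}\label{L:iso}
Let $L$ be simple and $p=p([L])$. Let $X$ be the set of objects of
length $n\ge1$ whose composition factors are all isomorphic to $L$. Then
$\df X\ge p$. If $p\ge2$ and $n\ge2$, then $\df X>p$. If $p=1$, the
objects of $X$ that are not uniserial form a set of defect greater than
$1$.
\end{lem}

\begin{proof}
If $p=0$, then $X=\{L^{\oplus n}\}$, which has defect $0$. Let $p\ge1$,
and consider the objects whose socle series has layers
$L^{\oplus a_1},\dots,L^{\oplus a_k}$. The single object $L^{\oplus a}$
has dimension $-a^2$ and defect $pa^2$. If $A$ is the socle of $P$, then
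$\dim\Hom(A,P/A)=a_1a_2$. By Lemma \ref{L:fib} and induction, the defect
is at least
\[
ps-u=p+(p-1)(s-1)+(s-1-u),
\]
where $s=\sum a_l^2$ and $u=\sum a_la_{l+1}$. Now
\[
2(s-u)=a_1^2+a_k^2+\sum(a_l-a_{l+1})^2\ge2,
\]
with equality only if every $a_l$ is $1$. The assertions follow.
\end{proof}

For $P\in\A$ and a set $Y$ of simple objects, let $t_YP$ be the largest
subobject, and $q_YP$ the largest quotient, whose composition factors
lie in $Y$.

\begin{prop}\label{P:bound}
We have $\df\LL(\gamma)\ge0$. If $P$ is general in a Lagrangian
component of $\LL(\gamma)$, then each composition factor of $P$ lies in
a family. Moreover, $P$ has a filtration with isotypic layers in which
each factor $L$ with $p([L])\ge1$ occurs in only one layer. That layer
is uniserial, and it is simple if $p([L])\ge2$.
\end{prop}

\begin{proof}
Fix distinct simple objects $L_1,\dots,L_k$, and consider the objects
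$P$ having exactly these composition factors, with any positive
multiplicities. Let $L$ be the first $L_l$ that occurs in the socle of
$P$. Take $t_LP$ as the first layer, and repeat with $P/t_LP$. Only
finitely many numerical types of filtration arise.

Since $\Hom(t_LP,P/t_LP)=0$, Lemmas \ref{L:fib} and \ref{L:iso} show
that the objects of a given type have defect at least $\sum p([L])$,
where the sum runs over the layers. Now let each $L_l$ vary in a family
or in a remainder. This raises the dimension by at most
$\sum_lp([L_l])$, and by less if a remainder is used. Each $L_l$ occurs
in at least one layer, so the defect is nonnegative. The stated
conditions are necessary for equality, by Lemma \ref{L:iso}.
\end{proof}

Put $I_Z=\{Z\}$ if $p_Z\ne1$, and $I_Z=\{(Z,n)\,;\,n\ge1\}$ if $p_Z=1$.
Let $\PP_Z$ be the free commutative monoid on $I_Z$. Thus $\PP_Z$ is
$\Z_{\ge0}$ in the first case and the set of partitions in the second.

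\begin{prop}\label{P:one}
The Lagrangian components for $\A_Z$ are indexed by $\PP_Z$. Their
general objects are as follows.

{\rm(a)} If $p_Z=0$ and $Z=\{L\}$, the object $L^{\oplus n}$.

{\rm(b)} If $p_Z\ge2$, an object with $n$ distinct general composition
factors.

{\rm(c)} If $p_Z=1$, a direct sum of uniserial isotypic objects, with
distinct general simple factors and with lengths given by the partition.
\end{prop}

\begin{proof}
Part (a) follows from \eqref{E:simple}.

(b) By Proposition \ref{P:bound}, a general object of a Lagrangian
component has distinct factors. Consider the stack of composition series
with $n$ distinct factors in $Z$. By repeated use of Lemma \ref{L:fib}
with $h=0$, it has defect $0$ and exactly one Lagrangian component. It
maps with finite fibres onto the set of objects with distinct factors.

(c) By \eqref{E:simple}, distinct members of $Z$ have no extensions. So
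every object of $\A_Z$ is a direct sum of isotypic objects. In a
Lagrangian component these summands are generically uniserial, by
Proposition \ref{P:bound}. It remains to show that the set $U_n$ of
uniserial objects of length $n$ has dimension $0$ and exactly one
component of that dimension.

This is clear for $n=1$. Let $B\in U_{n-1}$ have factor $L$. The spaces
$\Hom(L,B)$ and $\Hom(B,L)$ are one-dimensional. The pairs $(L,B)$ form
a stack of dimension $-1$, so by Lemma \ref{L:fib} the extensions
$0\to L\to P\to B\to0$ form a stack of dimension $0$, with one component
of that dimension. The object $P$ is uniserial exactly when the
extension class has nonzero restriction to the socle $L\subset B$. This
condition is open. In the exact sequence
\[
\Ext^1(B,L)\to\Ext^1(L,L)\to\Hom(L,B/L)^*,
\]
the middle term has dimension $2$ and the last has dimension at most
$1$. So the condition holds for a general class.
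\end{proof}

In cases (b) and (c), the socle and the top of a general object are
multiplicity free, and its factors avoid any given finite set.

\section{Crystal Structure on $\B$}

Let $\B$ be the set of Lagrangian components of all the $\LL(\gamma)$,
and write $[b]$ for the class of $b\in\B$. Put $I=\coprod_ZI_Z$. Set
$\gamma_i=\gamma_Z$ for $i=Z$ and $\gamma_i=n\gamma_Z$ for $i=(Z,n)$,
and define
\[
a_{ij}=(\gamma_i,\gamma_j).
\]
By \eqref{E:simple}, this matrix satisfies the conditions of Section 1.
The real indices are the families with $p_Z=0$. Let $\g$ be the
associated generalized Kac-Moody algebra.

Let $P$ be general in $b\in\B$. For $i=Z$, let $k_i$ be the number of
composition factors of $P$ in $Z$. For $i=(Z,n)$, let $k_i$ be the
number of members of $Z$ that have multiplicity exactly $n$ in $P$. Put
$\wt b=-\sum_ik_i\alpha_i$. By Proposition \ref{P:bound},
$[b]=\sum_ik_i\gamma_i$, and hence $\wt_i(b)=-(\gamma_i,[b])$.

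\begin{prop}\label{P:bij}
Let $Z$ be a family and let $P$ be general in $b\in\B$.

{\rm(a)} The objects $t_ZP$ and $P/t_ZP$ are general in components
$\pi_Z(b)\in\PP_Z$ and $e_Zb\in\B$. The map
$b\mapsto(\pi_Z(b),e_Zb)$ is a bijection
\[
\B\longrightarrow\PP_Z\times\{b'\in\B\,;\,\pi_Z(b')=0\}.
\]

{\rm(b)} The objects $\ker(P\to q_ZP)$ and $q_ZP$ are general in
components $e_Z^*b\in\B$ and $\pi^*_Z(b)\in\PP_Z$. The map
$b\mapsto(e_Z^*b,\pi_Z^*(b))$ is a bijection
\[
\B\longrightarrow\{b'\in\B\,;\,\pi^*_Z(b')=0\}\times\PP_Z.
\]

In both cases $P$ is a general extension of a general pair, and the
weights add.
\end{prop}

\begin{proof}
Stratify $\LL(\gamma)$ by the class of $t_ZP$. A stratum is identified
with $E(T)$, where $T$ consists of the pairs $(A,B)$ with $A\in\A_Z$ and
$t_ZB=0$. On $T$ we have $h=0$, and both factors of $T$ have nonnegative
defect by Proposition \ref{P:bound}. Lemma \ref{L:fib} and Proposition
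\ref{P:one} now give (a). If $p_Z\ge1$, the members of a general pair
have no common composition factor, so the weights add. Part (b) is dual.
\end{proof}

For $i\in I_Z$, define $\tf_ib$ by
\[
\pi_Z(\tf_ib)=\pi_Z(b)+i,\qquad e_Z(\tf_ib)=e_Zb.
\]
Let $\te_i$ be its partial inverse. Put $\ve_i(b)=\pi_Z(b)\in\Z_{\ge0}$
if $i$ is real, $\ve_i(b)=0$ if $i$ is imaginary, and
$\vp_i=\ve_i+\wt_i$. This makes $\B$ a crystal. If $i$ is imaginary,
then $a_{ij}\le0$ for all $j$, so $\vp_i\ge0$.

We write $b=[\bar b,\pi]_Z$ when $e_Z^*b=\bar b$ and $\pi_Z^*(b)=\pi$.

\begin{prop}\label{P:comm}
Let $b=[\bar b,\pi]_Z$ and $j\in I_{Z'}$.

{\rm(a)} If $Z'\ne Z$, then $\pi_{Z'}(b)=\pi_{Z'}(\bar b)$ and
$\tf_jb=[\tf_j\bar b,\pi]_Z$.

{\rm(b)} If $Z'=Z$ and $p_Z\ge1$, then
\[
\tf_jb=\begin{cases}[\tf_j\bar b,\pi]_Z&\text{if }\vp_j(\bar b)>0,\\
[\bar b,\pi+j]_Z&\text{if }\vp_j(\bar b)=0.\end{cases}
\]

{\rm(c)} If $Z'=Z$, $p_Z=0$ and $\pi=m$, then
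$\ve_j(b)=\ve_j(\bar b)+\max(0,m-\vp_j(\bar b))$, and
\[
\tf_jb=\begin{cases}[\tf_j\bar b,m]_Z&\text{if }\vp_j(\bar b)>m,\\
[\bar b,m+1]_Z&\text{otherwise.}\end{cases}
\]
\end{prop}

\begin{proof}
Let $P$ be general in $b$, and write $0\to\bar P\to P\to N\to0$ with
$N=q_ZP$. The object $\bar P$ has no nonzero quotient in $\A_Z$. By
Proposition \ref{P:bij}, the objects obtained from $P$ by successively
dividing by some $t$ or taking the kernel of some $q$ are general in the
corresponding components. So identities between such objects give
identities between components. We drop the subscript $Z$ from the
brackets.

(a) There are no nonzero maps from $\A_{Z'}$ to $\A_Z$. Hence
$t_{Z'}P=t_{Z'}\bar P$, and $q_Z(P/t_{Z'}P)=N$ with kernel
$\bar P/t_{Z'}\bar P$. That is,
\begin{equation}\label{E:a}
\pi_{Z'}(b)=\pi_{Z'}(\bar b),\qquad e_{Z'}b=[e_{Z'}\bar b,\pi].
\end{equation}
In particular, $e_{Z'}$ preserves $\pi_Z^*$. Put $x=\tf_j\bar b$. Since
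$e_{Z'}x=e_{Z'}\bar b$, we have $\pi_Z^*(x)=0$. Applying \eqref{E:a} to
$[x,\pi]$ shows that $[x,\pi]=\tf_jb$.

(b) Write $t=t_Z$, $e=e_Z$, $\gamma=\gamma_Z$ and $R=\bar P/t\bar P$.
The object $N$ has no composition factor in common with $\bar P$, and
$t\bar P$ has none in common with $R$.

Suppose that $(\gamma,[R])=0$. Then $\Ext^1(R,t\bar P)=0$ by
\eqref{E:CY}. So $t\bar P$ is a quotient of $\bar P$, and therefore it
vanishes. It follows that $(\gamma,[\bar b])=0$ and $\Ext^1(N,\bar P)=0$.
Thus $P=\bar P\oplus N$, and
\begin{equation}\label{E:b0}
\pi_Z(b)=\pi,\qquad eb=\bar b .
\end{equation}

Suppose that $(\gamma,[R])<0$. Then $(\gamma,[\bar b])<0$. If
$tP\ne t\bar P$, the class of $P$ vanishes in $\Ext^1(L,R)$ for some
simple subobject $L\subset N$. There are only finitely many such $L$.
For each of them, $\Ext^1(L,R)$ has dimension $-(\gamma,[R])>0$. The
maps
\[
\Ext^1(N,\bar P)\to\Ext^1(L,\bar P)\to\Ext^1(L,R)
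\]
are surjective, because $\Hom(\bar P,N/L)=0$ and $\Hom(t\bar P,L)=0$.
The class of $P$ is general, so $tP=t\bar P$. Hence
\begin{equation}\label{E:b1}
\pi_Z(b)=\pi_Z(\bar b),\qquad eb=[e\bar b,\pi].
\end{equation}

The first case occurs exactly when $\vp_j(\bar b)=0$, and then
\eqref{E:b0} gives the assertion. In both cases $R$ is general in
$e_Z^*eb$, so the case that occurs depends only on $eb$.

In the second case put $x=\tf_j\bar b$. Since $ex=e\bar b$, the
component $x$ also falls under the second case, and \eqref{E:b1} gives
$\pi_Z^*(x)=\pi_Z^*(e\bar b)=0$. Applying \eqref{E:b1} to $[x,\pi]$
shows that $[x,\pi]=\tf_jb$.

(c) Let $Z=\{L\}$, $e=e_Z$ and $\vp=\vp_j(\bar b)$. Since
$\Hom(\bar P,L)=0$, equation \eqref{E:CY} gives
$\dim\Ext^1(L,\bar P)=\vp$. The extension class is a general linear map
$\C^m\to\Ext^1(L,\bar P)$, and its kernel is
$\Hom(L,P)/\Hom(L,\bar P)$. Hence
\begin{equation}\label{E:c}
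\ve_j(b)=\ve_j(\bar b)+\max(0,m-\vp),\qquad eb=[e\bar b,\min(m,\vp)].
\end{equation}
If $\vp\le m$, this shows at once that $\tf_jb=[\bar b,m+1]$.

Let $\vp>m$, and write $x=\tf_j\bar b=[\bar x,m']$. From $ex=e\bar b$
and \eqref{E:c}, we get $e\bar x=e\bar b$ and
$\min(m',\vp_j(\bar x))=0$. Suppose that $m'>0$, so that
$\vp_j(\bar x)=0$. Since $\vp_j(y)+\ve_j(y)=\vp_j(ey)$ for every $y$, we
obtain $\ve_j(\bar x)=\ve_j(\bar b)+\vp$. Then \eqref{E:c} gives
\[
\ve_j(x)=\ve_j(\bar b)+\vp+m'\ge\ve_j(\bar b)+2,
\]
which is false. So $m'=0$. As $\vp_j(x)=\vp-1\ge m$, equation
\eqref{E:c} applied to $[x,m]$ shows that $[x,m]=\tf_jb$.
\end{proof}

For $i\in I_Z$ and $b=[\bar b,\pi]_Z$, let $m=\ve_i^*(b)$ be the
coefficient of $i$ in $\pi$. Define
\[
\Psi_i(b)=[\bar b,\pi-mi]_Z\ot b_i(-m).
\]
By Proposition \ref{P:comm}, the operator $\tf_j$ preserves $\ve_i^*$
for $j\ne i$, and $\tf_i$ does not decrease it.

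\begin{thm}\label{T:inf}
Each $\Psi_i\colon\B\to\B\ot B_i$ is a strict embedding, and $\B$ is
isomorphic to $B(\infty)$.
\end{thm}

\begin{proof}
The map $\Psi_i$ is injective and preserves weights. Its image consists
of the elements $x\ot b_i(-m)$ with $\ve_i^*(x)=0$.

Put $b'=[\bar b,\pi-mi]_Z$. If $p_Z\ne1$, then $b'=\bar b$. If $p_Z=1$,
then $(\gamma_Z,\gamma_Z)=0$. So $\vp_i(b')=\vp_i(\bar b)$ in all cases.
Comparing Proposition \ref{P:comm} with \eqref{E:tensor}, we see that
$\Psi_i$ preserves every $\ve_j$ and commutes with every $\tf_j$. Here
for imaginary $j=i$ we use $\wt_i\ge0$.

It follows that $\te_j\Psi_i(b)=\Psi_i(\te_jb)$ whenever $\te_jb\ne0$.
Conversely, suppose that $y=\te_j\Psi_i(b)$ is nonzero. Its first factor
is $b'$ or $\te_jb'$, and $\ve_i^*$ vanishes on both. So $y=\Psi_i(x)$
for some $x$. Then $\tf_jx=b$, and $\te_jb\ne0$. Thus $\Psi_i$ is
strict.

The zero object gives the only element of weight $0$. For any other $b$,
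the socle of a general object contains a member of some family $Z$, by
Proposition \ref{P:bound}. Then $\pi_Z(b)\ne0$, so some $\te_ib$ is
nonzero. Proposition \ref{P:rec} (a) applies.
\end{proof}

\begin{example}
In case (ii), let $\A$ consist of the modules $(x,x^*)$ on whose
composition factors $x$ vanishes. These form the semi-nilpotent
varieties of \cite{BSV}. The simple objects are the simple
representations of the opposite quiver. For each $\gamma$ they form an
empty set or a single family, and the vectors $\gamma$ that occur are
listed in \cite{LP}. Theorem \ref{T:inf} therefore gives a crystal for
every quiver, with loops and oriented cycles allowed. For an acyclic
quiver it is the crystal of \cite{KS}.
\end{example}

\section{Crystal Structure on $\B^\W$}

Let $\W$ be an irreducible constructible set of objects of $\mathcal C$,
of class $\omega$ and defect $0$. Assume that
\[
\Hom(L,W)=\Hom(W,L)=0
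\]
for all $W\in\W$ and all simple $L\in\A$. By \eqref{E:CY}, the integers
$\la_i=-(\gamma_i,\omega)$ are nonnegative. Let $\la$ be a dominant
weight with $\langle h_i,\la\rangle=\la_i$.

Consider the objects $F$ that have no nonzero map to an object of $\A$
and that fit into an exact sequence
\begin{equation}\label{E:frame}
0\to A\to F\to W\to0,\qquad A\in\A,\quad W\in\W .
\end{equation}
The subobject $A$ is determined by $F$, as the largest subobject that
lies in $\A$. Let $\B^\W$ be the set of Lagrangian components of these
sets of objects, for all classes of $A$.

\begin{prop}\label{P:sub}
The map $F\mapsto A$ identifies $\B^\W$ with the set of $b\in\B$ such
that
\begin{itemize}
\item[(i)] $\ve_i^*(b)\le\la_i$ for every real $i$,
\item[(ii)] $\ve_i^*(b)=0$ for every imaginary $i$ with $\la_i=0$.
\end{itemize}
\end{prop}

\begin{proof}
By Lemma \ref{L:fib}, the Lagrangian components of the stack of all
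sequences \eqref{E:frame} correspond to the elements $b\in\B$. We must
decide for which $b$ a general extension has $\Hom(F,L)=0$ for every
simple $L$.

The space $\Hom(F,L)$ is the kernel of $\Hom(A,L)\to\Ext^1(W,L)$. These
maps are determined by the image of the extension class in
$\Ext^1(W,A/\operatorname{rad}A)$. That image is general, because
$\Hom(\operatorname{rad}A,W)=0$. So the condition is
\[
\dim\Hom(A,L)\le\dim\Ext^1(W,L)=-([L],\omega)\quad\text{for all }L.
\]
If $L$ is the member of a real family $i$, the left side is
$\ve_i^*(b)$. If $L$ lies in a family $Z$ with $p_Z\ge1$, the left side
is at most $1$ by Proposition \ref{P:one}. It is nonzero for some such
$L$ exactly when $\pi_Z^*(b)\ne0$. This gives (i) and (ii).
\end{proof}

Give $b\in\B^\W$ the weight $\la+\wt b$. Define $\te_i$, $\tf_i$ and
$\ve_i$ as on $\B$, except that $\tf_ib=0$ when $\tf_ib$ does not lie in
$\B^\W$. Since $t_ZF=t_ZA$, the operator $\te_i$ removes a subobject of
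type $i$ from a general $F$.

\begin{thm}\label{T:la}
The map $b\mapsto b\ot t_\la\ot c$ identifies $\B^\W$ with a connected
component of $\B\ot T_\la\ot C$. Hence $\B^\W\cong B(\la)$.
\end{thm}

\begin{proof}
Let $b\in\B^\W$ and $i\in I_Z$, and write $b=[\bar b,\pi]_Z$ and
$m=\ve_i^*(b)$. We claim that
\begin{equation}\label{E:phi}
\vp_i(b)+\la_i\ge0,\quad\text{with equality exactly when }
\tf_ib\notin\B^\W,
\end{equation}
where $\vp_i$ and $\tf_i$ are computed in $\B$.

If $i$ is real, Proposition \ref{P:comm} (c) gives
$\vp_i(b)=\max(\vp_i(\bar b)-2m,-m)$. As $m\le\la_i$, the inequality
holds. Equality means that $m=\la_i$ and $\vp_i(\bar b)\le m$, which
says that $\ve_i^*(\tf_ib)>\la_i$.

If $i$ is imaginary, both $\vp_i(b)$ and $\la_i$ are nonnegative. If
$\la_i>0$, then $\tf_ib\in\B^\W$. If $\la_i=0$, then $b=\bar b$, and
Proposition \ref{P:comm} (b) shows that $\ve_i^*(\tf_ib)>0$ exactly when
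$\vp_i(b)=0$. This proves \eqref{E:phi}.

By \eqref{E:tensor} and \eqref{E:phi}, the map preserves every $\ve_i$
and commutes with every $\tf_i$. The operators $\te_i$ do not increase
any $\ve_j^*$, so they preserve $\B^\W\sqcup\{0\}$. It follows that the
image is closed under all $\te_i$ and $\tf_i$, and that each of its
elements is joined to $\mathbf 1\ot t_\la\ot c$. Theorem \ref{T:inf} and
Proposition \ref{P:rec} (b) complete the proof.
\end{proof}

\section{Beauville--Mukai and Hitchin Fibres}

Let $S$ be a projective K3 surface, an abelian surface, or $T^*X$ for a
smooth projective curve $X$ of genus $g\ge2$. Let $C_1,\dots,C_r$ be
distinct integral projective curves in $S$. For a pure sheaf $F$, the
divisor $[F]$ is its Fitting support. So the sheaves of a given class
form a fibre of the Beauville--Mukai or Hitchin map.

For $\theta\in\Q^r$, call $F$ \emph{$\theta$-semistable} if
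$\chi(F)=\theta\cdot[F]$ and $\chi(G)\le\theta\cdot[G]$ for every
subsheaf $G$. Semistability of slope $\mu$ for a polarization $H$ is the
case $\theta_j=\mu\,H\cdot C_j$. Let $\A_\theta$ be the category of
$\theta$-semistable sheaves. Its simple objects are the $\theta$-stable
sheaves.

\begin{lem}\label{L:isotropic}
A constructible set of sheaves with $\End=\C$, fixed Euler
characteristic and Fitting support $D$ has dimension at most
$\frac12D^2+1$ in the moduli space. The category $\A_\theta$ is
admissible.
\end{lem}

\begin{proof}
For $S=T^*X$, the fibres of the Hitchin map on the stack of rank $n$
Higgs bundles have pure dimension $n^2(g-1)=\frac12D^2$ \cite{BD,Gi}.
This gives the bound.

Let $S$ be projective, with symplectic form $\sigma$. The moduli space
of sheaves with $\End=\C$ is smooth and symplectic of dimension $D^2+2$
\cite{Mu}. We recall why our set is isotropic. Let $\mathcal F$ be a
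family of these sheaves over a smooth variety $T$. Up to a constant, the
pull-back of the symplectic form to $T$ is obtained by applying the
correspondence $\mathrm{ch}_2(\mathcal F)$ to $\sigma$
\cite[Chapter 10]{HL}. Since $\mathcal F$ is supported on $T\times D$,
this class is a rational combination of subvarieties
$\Gamma\subset T\times D$ \cite[\S18.1]{Fu}. Each $\Gamma$ contributes
the trace of the pull-back of $\sigma$ to $\Gamma$. That pull-back
vanishes, because $\Gamma\to S$ factors through a curve.

This proves the bound, which is condition (c) of Definition
\ref{D:adm}. Conditions (a) and (b) are the usual properties of
semistable sheaves: the category is abelian and closed under extensions,
and semistability is open and bounded \cite{HL}.
\end{proof}

Theorem \ref{T:inf} now gives the following.

\begin{thm}\label{T:sheaves}
The Lagrangian components of the stacks of $\theta$-semistable sheaves
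with Fitting support $\sum_jd_jC_j$, for all $d\in\Z_{\ge0}^r$, form the
crystal $B(\infty)$ of a generalized Kac-Moody algebra $\g_\theta$. It
has one simple root for each Lagrangian component $Z$ of the stable
locus whose support $D_Z$ has $D_Z^2\ne0$. It has one simple root of
class $nD_Z$, for each $n\ge1$, when $D_Z^2=0$. The Cartan matrix is the
negative of the intersection matrix of these classes.
\end{thm}

For an effective divisor $D$, let $M(D)$ be the moduli space of stable
sheaves with Fitting support $D$ and $\chi=1$. Stability here means that
every nonzero quotient has $\chi\ge1$, or equivalently that every proper
subsheaf has $\chi\le0$ \cite[Lemma 2.4]{Le}.

Choose $J\subset\{1,\dots,r\}$ and a nonzero effective divisor $D_0$
supported on the curves $C_j$ with $j\notin J$. Let $\A$ be the category
of semistable sheaves with $\chi=0$ supported on $\bigcup_{j\in J}C_j$,
and let $\g_J$ be its algebra. Let $\B(D_0,J)$ be the set of Lagrangian
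components of all the spaces $M(D_0+\sum_{j\in J}d_jC_j)$. Call such a
component \emph{primitive} if its general member has no nonzero subsheaf
in $\A$.

\begin{thm}\label{T:BM}
The set $\B(D_0,J)$ is a $U_q(\g_J)$-crystal, and
\[
\B(D_0,J)\cong\coprod_{\W\text{ primitive}}B(\la_\W).
\]
Here $\langle h_i,\la_\W\rangle=\gamma_i\cdot D_\W$, where $D_\W$ is the
Fitting support of the sheaves in $\W$.
\end{thm}

\begin{proof}
Let $F$ be a stable sheaf in one of these spaces. Every subsheaf
supported on $\bigcup_{j\in J}C_j$ is proper, so it has $\chi\le0$. If
$G,G'\subset F$ lie in $\A$, then
\[
0\ge\chi(G+G')=-\chi(G\cap G')\ge0,
\]
so $G+G'\in\A$. Hence $F$ has a largest subsheaf $A$ in $\A$.

Put $W=F/A$. Its nonzero quotients have $\chi\ge1$, so it is stable.
Neither $F$ nor $W$ has a nonzero map to an object of $\A$, since the
image would have both $\chi\ge1$ and $\chi\le0$. The image of a map from
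an object of $\A$ to $W$ has both $\chi\ge0$ and $\chi\le0$. So it lies
in $\A$, and it vanishes by the maximality of $A$.

Conversely, let $W$ be stable with $\chi=1$, and let $F$ be an extension
of $W$ by $A\in\A$ that has no nonzero map to an object of $\A$. Let $G$
be a nonzero quotient of $F$, and let $A'\subset G$ be the image of $A$.
Then $\chi(A')\ge0$, and $G/A'$ is a quotient of $W$. If $G\ne A'$, this
gives $\chi(G)\ge1$. If $G=A'$, then $\chi(G)=0$ would imply $G\in\A$,
which is excluded. So $F$ is stable.

Stratify each space by the class of $A$. The possible $A$ and the
possible $W$ both form sets of nonnegative defect, by Proposition
\ref{P:bound} and Lemma \ref{L:isotropic}. By Lemma \ref{L:fib}, in a
Lagrangian component the sheaf $W$ is general in a primitive component
$\W$. Shrink $\W$ so that none of its members has a nonzero subsheaf in
$\A$. Then $\B(D_0,J)=\coprod_\W\B^\W$, and Theorem \ref{T:la} applies.
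\end{proof}

In particular, the number of Lagrangian components of $M(D)$ is a sum of
weight multiplicities of the modules $V(\la_\W)$.

\begin{rem}\label{R:pure}
All components are Lagrangian when $S=T^*X$, by \cite{BD,Gi}. The same
holds for $M(D)$ on a K3 surface when $H^1(S,\mathcal O(D))=0$, for
instance when $D$ is nef and big. Indeed, $M(D)$ is then a fibre of a
map from a smooth variety of dimension $D^2+2$ to a projective space of
dimension $\frac12D^2+1$.
\end{rem}

\begin{example}
Suppose that the curves in $J$ form an ADE configuration. A simple
$L\in\A$ has $[L]^2<0$, so $[L]\cdot C_j<0$ for some $j\in J$. By
\eqref{E:CY}, there is a nonzero map between $L$ and
$\mathcal O_{C_j}(-1)$, so these sheaves are isomorphic. Thus $\g_J$ has
the given ADE type, and Theorem \ref{T:BM} gives the decomposition of
\cite[Theorem C(3)]{Le}.
\end{example}

\begin{example}
Suppose that $J$ consists of one smooth fibre $E$ of an elliptic K3
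surface. A stable sheaf supported on $E$ is an $\mathcal O_E$-module, so
the simple objects of $\A$ are the line bundles of degree $0$. They form
one family, with $p=1$. If $D_0\cdot E>0$, each $B(\la_\W)$ is the set
of all partitions.
\end{example}

\begin{example}
Suppose that $r=1$ and $C_1^2>0$. Then all $a_{ij}$ are negative and
$U_q^-(\g_\theta)$ is a free algebra. So every semistable Lagrangian
component is $\tf_{i_1}\cdots\tf_{i_k}\mathbf 1$ for a unique word in
the stable ones. For the corresponding count on the global nilpotent
cone, see \cite{Se}.
\end{example}

Varying $\theta$ decomposes the stable components as well.

\begin{cor}\label{C:gen}
Let $b$ be a Lagrangian component of $\theta$-semistable sheaves whose
support $D$ has at least two distinct irreducible components. Then, for
some $\theta'$, we have $b=\tf_{i_1}\cdots\tf_{i_k}\mathbf 1$ in the
crystal of $\A_{\theta'}$, where each $i_l$ comes from a family of
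stable sheaves with support strictly smaller than $D$. Hence all
Lagrangian components are obtained recursively from stable components on
the divisors $nC_j$.
\end{cor}

\begin{proof}
We may assume that every $C_j$ occurs in $D$. Let $F$ be general in $b$.
For each class $d'\le D$, the largest Euler characteristic of a subsheaf
of class $d'$ is a constructible function of $F$, so it is generically
constant. The parameters for which $F$ is semistable therefore form a
nonempty rational polyhedron $\Theta$, independent of the general $F$.
It lies in the affine space $\theta'\cdot D=\chi(F)$, which has positive
dimension.

The largest subsheaf supported on $C_j$ bounds $\theta'_j$ from below.
So $\Theta$ is bounded. At a vertex $\theta'$ of $\Theta$, some nonzero
proper subsheaf $G$ has $\chi(G)=\theta'\cdot[G]$. Thus $F$ is strictly
$\theta'$-semistable, and its composition factors in $\A_{\theta'}$ have
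support strictly smaller than $D$. Theorem \ref{T:sheaves} gives the
required expression. The last assertion follows by induction on $D$.
\end{proof}

\end{document}
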